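\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\def\R{{\mathbb R}} \def\T{{\mathbb T}} \def\Z{{\mathbb Z}} \def\K{{\mathbb K}}
\def\E{{\mathbb E}} \def\PP{{\mathbb P}}
\newcommand{\cc}{\curvearrowright}
\newcommand{\cl}{\operatorname{cl}}

\begin{document}
\title{Isomorphism to Bernoulli Shifts for Some Algebraic Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a countably infinite group and let $f\in M_n(\Z(G))$ have an $\ell^2$ formal inverse. Hayes proved that the algebraic action $G\cc X_f$ is weakly contained in a Bernoulli shift. We prove that it is a direct factor of a Bernoulli shift. In particular, it is Bernoulli if it is faithful and $G$ is amenable. For arbitrary $G$ and lopsided $f\in\Z(G)$, we prove that $G\cc X_f$ is isomorphic to a Bernoulli shift, apart from one explicit family of nonfaithful actions. This answers a question of Lind and Schmidt. We also construct a free algebraic action of an abelian group which has completely positive entropy and is not a factor of a Bernoulli shift.
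\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $G$ is a countably infinite group and $\T=\R/\Z$. A matrix $f\in M_n(\Z(G))$ defines an \emph{algebraic action} of $G$, by left shifts, on the compact group
\[X_f=\{x\in(\T^G)^{\oplus n}:xf^*=0\},\]
which is the Pontryagin dual of $\Z(G)^{\oplus n}/\Z(G)^{\oplus n}f$. Here $x$ is a row vector and $(f^*)_{ij}(g)=f_{ji}(g^{-1})$. Compact groups always carry their Haar measures, and $\cong$ denotes isomorphism of probability measure-preserving actions. An \emph{$\ell^2$ formal inverse} of $f$ is a matrix $\xi\in M_n(\ell^2(G,\R))$ with $f\xi=\xi f=1$. Extending work of Bowen \cite{Bow11}, Hayes \cite[Theorem 1.1]{H1} showed that if $f\notin GL_n(\Z(G))$ has such an inverse, then $G\cc X_f$, taken modulo its finite kernel, is weakly equivalent to a Bernoulli shift. This means that each of the two actions can approximate the statistics of every finite partition of the other over every finite subset of $G$. Our aim is to replace these approximations by factor maps and isomorphisms.

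There have been two lines of progress since \cite{H1}. The first weakens the hypothesis: weak containment in a Bernoulli shift holds if $f$ is injective on $\ell^2(G)^{\oplus n}$, and it holds for every algebraic action whose square summable homoclinic points are dense \cite{H2}. The second strengthens the conclusion in the presence of an order. Call $f\in\Z(G)$ \emph{lopsided} if $|f(g_0)|>\sum_{g\ne g_0}|f(g)|$ for some $g_0\in G$. Lind and Schmidt \cite{LS} showed that $3-a-b$ defines a Bernoulli action of the free group $\langle a,b\rangle$. Suppose more generally that $f$ is lopsided and that some invariant partial order on $G$ puts $g_0$ below the rest of the support of $f$. Then $X_f$ is a factor of a Bernoulli shift by Hayes \cite{H3}, who also treats certain harmonic models, and it is Bernoulli by Li and Liu \cite{LL}, who also treat certain matrices. The order condition rules out, for example, torsion groups and all nonconstant self-adjoint lopsided elements with $g_0=e$.

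Our first theorem needs only the hypothesis of \cite{H1}.

\begin{thm}\label{T:split}
Suppose that $f\in M_n(\Z(G))$ has an $\ell^2$ formal inverse. Then
\[X_f\times(\T^G)^{\oplus n}\cong(\T^G)^{\oplus n}.\]
In particular, $G\cc X_f$ is a factor of a Bernoulli shift. Moreover:
\begin{enumerate}[(i)]
\item if $G$ is amenable and acts faithfully on $X_f$, then $G\cc X_f$ is isomorphic to a Bernoulli shift, whose entropy is the logarithm of the Fuglede--Kadison determinant of $f$;
\item if $G$ is nonamenable, then $G\cc X_f$ is a factor of every nontrivial Bernoulli shift.
\end{enumerate}
\end{thm}

For nonamenable groups, factors of Bernoulli shifts need not be Bernoulli. Lind and Schmidt \cite[Section 8]{LS} asked whether every lopsided element, over an arbitrary group, defines a Bernoulli action. They noted that this was open even for free groups. Our second theorem is a complete answer.

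\begin{thm}\label{T:iso}
Let $f\in\Z(G)$ be lopsided. Then $G\cc X_f$ is isomorphic to a Bernoulli shift with finite base entropy, unless
\begin{equation}\label{E:exception}
f=\pm g\,(M+(M-1)s)
\end{equation}
for some $g\in G$, some $M\ge2$ and some central $s\in G$ of order two. In that case $X_f\neq 0$ and $s$ acts trivially, so the action is not Bernoulli.
\end{thm}

Here are some examples. Theorem \ref{T:iso} applies to $5-a-a^{-1}-b-b^{-1}$ over the free group, and to every lopsided element over a torsion-free group with property (T). Theorem \ref{T:split} applies to every harmonic model whose support generates a subgroup of growth degree at least five, possibly infinite, since these have $\ell^2$ formal inverses \cite{H3}. Li and Liu \cite{LL} ask whether $X_f$ is Bernoulli whenever $G$ is torsion-free and $f$ is invertible in $\ell^1(G)$. Theorem \ref{T:split} gives a positive answer for amenable $G$, such as the Heisenberg group. We do not decide their question for all nonamenable $G$, but we show that such an $X_f$ is always a direct factor of a Bernoulli shift with finite base entropy (Corollary \ref{C:expansive}).

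Our last theorem shows that Theorem \ref{T:split} does not extend to the generality of \cite{H2}.

\begin{thm}\label{T:example}
There are a countably infinite abelian group $G$ and a closed invariant subgroup $X\le(\Z/2\Z)^G$ whose finitely supported points are dense, such that $G\cc X$ is essentially free, has completely positive entropy and is weakly equivalent to a Bernoulli shift, but is not a factor of any Bernoulli shift.
\end{thm}

For algebraic actions of $\Z^d$, completely positive entropy implies Bernoullicity by Rudolph and Schmidt \cite{RS}. The corresponding statement for amenable groups is listed as open in \cite{H3,LL}, and Theorem \ref{T:example} disproves it. For recent related work on Bernoullicity of unique equilibrium measures, see Austin \cite{Aus}.

The proofs draw on several earlier ideas. Theorem \ref{T:split} is in the spirit of Lind's splitting of skew products \cite{Lin}, and uses Hayes's measurable convolution by $\ell^2$ vectors \cite{H2}. For Theorem \ref{T:iso} we code $X_f$, together with some auxiliary randomness, by signed cycle-rooted forests of the kind in \cite{For,Ken}. The coding is a signed, infinite-volume relative of the rotor-routing bijection \cite{HLMPPW}, with ties broken by a generic shift as in \cite{McD}. We explore the forest one branch at a time, as in Wilson's algorithm \cite{Wil}, using a decomposition in the style of Kalikow \cite{Kal} and a clan of ancestors argument \cite{FFG}. Each stage is made Bernoulli by relative Ornstein theory along an element of the full group, a device from \cite{Bow12,Sew}. Finally, we extract the auxiliary randomness from $X_f$ itself. Unlike those of \cite{LS,LL}, the resulting isomorphism is not explicit.

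\section{Preliminaries on Bernoulli extensions}

A \emph{system} is a measure-preserving action of $G$ on a standard probability space, and \emph{free} means essentially free. We identify a jointly invariant family of random objects with the system it generates. We write $H$ for Shannon entropy. We will use the following known results.

\begin{enumerate}[(F1)]
\item Bernoulli shifts over $G$ with equal base entropy are isomorphic \cite{Sew}. We write $B_h$ for the one with base entropy $h\in[0,\infty)$. Thus $\prod_kB_{h_k}\cong B_{\sum h_k}$ whenever the sum is finite.
\item If $G$ is nonamenable and $h>0$, then $B_h$ factors onto $[0,1]^G$ \cite{Bow19}.
\item A faithful mixing system is free \cite{TD}.
\item If $G$ is amenable, then every free factor of a Bernoulli shift is Bernoulli \cite{OW}.
\item Let $(V_k,Y_k)_{k\in\Z}$ be a finite-valued ergodic process such that the $Y_k$ are conditionally independent given $V=(V_k)_k$. Then it is isomorphic, by a map fixing $V$, to the product of $V$ with an i.i.d.\ process of entropy $H(Y_0|V)$. This is a special case of Thouvenot's theorem on relatively very weak Bernoulli processes \cite{Tho,Kie}.
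\end{enumerate}

Let $\Omega$ be a system. An \emph{independent extension} of $\Omega$ is a system generated by $\Omega$ and a countably-valued invariant process $(Y_g)_{g\in G}$ whose coordinates are conditionally independent given $\Omega$. Its \emph{entropy} is $H(Y_e|\Omega)$.

\begin{lem}\label{L:indep}
Let $\Omega$ be free and ergodic. Suppose that $\Omega'$ is obtained from $\Omega$ by a finite or infinite sequence of independent extensions whose entropies have sum $h<\infty$. Then $\Omega'\cong\Omega\times B_h$, by an isomorphism which is the identity on $\Omega$.
\end{lem}

\begin{proof}
First consider one extension by a two-valued process. By freeness we may regard $Y_g$ as a label on the point $g^{-1}\omega$. Given $\omega$, the points of its orbit then have independent labels, and the law of each label is a measurable function of the point.

The full group of $G\cc\Omega$ contains an ergodic transformation $T$ \cite[Theorem 3.5]{Kec}. By Dye's theorem we may take $T$ to have zero entropy, and so to have a finite generator. Apply (F5) to this generator and the labels of the points $T^k\omega$. We obtain an invertible recoding of the labels on each $T$-orbit into i.i.d.\ labels of entropy $h$, and it does not depend on a choice of base point in the $T$-orbit. Recode on all the $T$-orbits in $G\omega$ simultaneously. This map is $G$-equivariant and invertible, and the new labels are i.i.d.\ given $\omega$, as required.

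Since $\Omega\times B_h$ is again free and ergodic, we may iterate, and (F1) gives the lemma for sequences of two-valued extensions. A general independent extension, with values in $\{1,2,\dots\}$, is the sequence of independent extensions by the processes $1_{\{Y_g=k\}}$, $k\geq 1$. Their entropies add up to $H(Y_e|\Omega)$ by the chain rule.
\end{proof}

\section{Splitting}

\begin{proof}[Proof of Theorem \ref{T:split}]
Let $\xi$ be an $\ell^2$ formal inverse of $f$. Put $V=(\T^G)^{\oplus n}$, and define $\pi\colon V\to V$ by $\pi(u)=uf^*$. The kernel of $\pi$ is $X_f$. The dual map $\alpha\mapsto\alpha f$ is injective because $(\alpha f)\xi=\alpha$, so $\pi$ is onto.

For $y\in V$, let $\widetilde y$ be the lift of $y$ with coordinates in $[-1/2,1/2)$. Under Haar measure these coordinates are bounded and i.i.d.\ with mean zero. Hence the series defining each coordinate of $\widetilde y\xi^*$ converges unconditionally in $L^2(V)$. Reducing modulo $1$, we obtain an almost everywhere defined equivariant map
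\[S\colon V\to V,\qquad S(y)=\widetilde y\xi^*\bmod 1.\]
As $f$ has finite support, $(\widetilde y\xi^*)f^*=\widetilde y(f\xi)^*=\widetilde y$ almost surely. So $\pi(S(y))=y$.

Consider the equivariant map $X_f\times V\to V$ given by $(x,y)\mapsto x+S(y)$. The image of the product measure is invariant under translation by $X_f$, and $\pi$ maps it to Haar measure. It is therefore Haar measure on $V$. The map has the almost everywhere inverse $u\mapsto(u-S(\pi(u)),\pi(u))$, so it is an isomorphism.

In particular, $X_f$ is a factor of a Bernoulli shift and is mixing. Part (ii) follows from (F2). Part (i) follows from (F3), (F4) and the entropy formula of \cite{LT}, which applies since $f$ is injective on $\ell^2(G)^{\oplus n}$ \cite[Proposition 2.2]{H1}.
\end{proof}

\section{Signed forests}\label{S:forests}

Let $f\in\Z(G)$ be lopsided. Multiplying $f$ on the left by $\pm g$ does not change $X_f$, so we may write, without cancellation,
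\begin{equation}\label{E:arrows}
f^*=M-\sum_{j=0}^{M-1}\sigma_js_j,\qquad\sigma_j\in\{0,1,-1\},\quad\sigma_0=0,\quad s_j\in G\setminus\{e\}.
\end{equation}
We assume $M\ge2$, since otherwise $X_f=0$. We call $j$ an \emph{arrow}, and say it is \emph{null} if $\sigma_j=0$. A non-null arrow $j$ placed at $u\in G$ has \emph{head} $us_j$. The \emph{sign} of a path of non-null arrows is the product of their $\sigma_j$.

Let $\Delta$ be the $G\times G$ matrix such that $x\Delta=xf^*$ for row vectors $x$. For $A\subseteq G$, let $\Delta_A$ be its $A\times A$ submatrix. The Neumann series for $\Delta_A^{-1}$ converges in the operator norms of $\ell^1$ and $\ell^\infty$, uniformly in $A$. Hence $Q_A(v)=(\Delta_A^{-1})_{vv}$ is continuous in $A\ni v$, for the product topology on subsets of $G$.

A \emph{configuration} on $A$ is a map $\rho\colon A\to\{0,\dots,M-1\}$. We say that $u$ is a \emph{child} of $v\in A$ if $\rho_u$ is non-null with head $v$. Let $P_\rho$ be the $A\times A$ matrix whose $(u,v)$ entry is $\sigma_{\rho_u}$ if $u$ is a child of $v$, and is $0$ otherwise. For finite $A$, multilinearity in the rows gives
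\begin{equation}\label{E:det}
\det\Delta_A=\sum_\rho\det(1-P_\rho),\qquad\text{where}\quad\det(1-P_\rho)=\prod_{\text{cycles $C$ of }\rho}(1-\operatorname{sign}C).
\end{equation}
So $\mu_A(\rho)=\det(1-P_\rho)/\det\Delta_A$ defines a probability measure.

To obtain the \emph{branch of $u$ in $A$}, follow the arrows of $\rho$ from $u$, up to and including the first arrow which is null, leaves $A$, or leads to a vertex already visited. Consider a possible finite branch $\gamma$, with distinct vertices $u=v_1,\dots,v_k\in A$ carrying arrows $j_1,\dots,j_k$. Put $\operatorname{wt}(\gamma)=1-\operatorname{sign}C$ if $\gamma$ closes a cycle $C$, and $\operatorname{wt}(\gamma)=1$ otherwise. For any $A\ni u$, define
\begin{equation}\label{E:branch}
p_u(\gamma|A)=\operatorname{wt}(\gamma)\prod_{i=1}^kQ_{A\setminus\{v_1,\dots,v_{i-1}\}}(v_i),
\end{equation}
and set $p_u(\gamma|A)=0$ if $\gamma$ is not a possible branch in $A$. When $A$ is finite, the product in \eqref{E:branch} equals $\det\Delta_{A\setminus\gamma}/\det\Delta_A$ by Cramer's rule. Thus, by \eqref{E:det}, $p_u(\cdot|A)$ is the law of the branch of $u$ under $\mu_A$, and given that this branch is $\gamma$, the remaining arrows have law $\mu_{A\setminus\gamma}$.

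We first show that a branch can be sampled by inspecting $A$ on a random finite set whose law does not depend on $A$.

\begin{lem}\label{L:sample}
\leavevmode
\begin{enumerate}[(i)]
\item For every $A\ni e$, $p_e(\cdot|A)$ is a probability measure, and its mean length is bounded independently of $A$. Also $Q_A(e)>0$.
\item For every $\delta>0$ there are a random finite set $K\ni e$ with $\E|K|^2<\infty$ and $H(K)<\delta$, an independent uniform variable $U\in[0,1]$, and a measurable function $\Phi$ with the following property. For every $A\ni e$, the branch $\Phi(K,U,A\cap K)$ has law $p_e(\cdot|A)$ and has its vertices in $K$.
\end{enumerate}
\end{lem}

\begin{proof}
A \emph{word} is a nonempty finite sequence $w$ of arrows, all non-null except possibly the last. Let $K(w)$ be the set of vertices visited when $w$ is read from $e$, including the final head if there is one. We first show that
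\begin{equation}\label{E:words}
p_e(\gamma|A)=\sum_{w:\gamma(w)=\gamma}2M^{-|w|}\alpha(w,A),
\end{equation}
where $\gamma(w)$ depends only on $w$, and $\alpha(w,A)\in[0,1]$ depends only on $w$ and $A\cap K(w)$.

Fix a possible branch $\gamma$ in $A$. An \emph{$i$-excursion} is a path of non-null arrows in $G\setminus\{v_1,\dots,v_{i-1}\}$ which starts at $v_i$ and ends at its first return to $v_i$. Give a path of length $l$ the weight $M^{-l}$. The $i$-excursions have total weight less than $1$, since this is the return probability of a killed random walk. Let $n_i$ be the total weight of the negative ones; it does not depend on $A$. Call an excursion \emph{good} if it is positive and contained in $A$, or negative and not contained in $A$. Let $c_i$ be the total weight of the good $i$-excursions. The signed weight of the $i$-excursions contained in $A$ is $c_i-n_i$, so the Neumann series gives
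\[Q_{A\setminus\{v_1,\dots,v_{i-1}\}}(v_i)=\frac1{M(1+n_i-c_i)}=\frac1M\sum_{m\ge0}\frac{c_i^m}{(1+n_i)^{m+1}}>0.\]
Substitute this into \eqref{E:branch} and expand. The terms are indexed by the words obtained from $j_1\cdots j_k$ by inserting a string of good $i$-excursions before each $j_i$. Such a word determines $\gamma$ and the strings, since $j_i$ is the last arrow read at $v_i$. This proves \eqref{E:words}. Note that the one-letter word $0$ has $\alpha(0,A)=1/(2+2n_1)\ge1/4$.

(i): The sum of $2M^{-|w|}$ over the words of length $l$ is at most $2(1-1/M)^{l-1}$. By \eqref{E:words}, the mean length is uniformly bounded and $\sum_\gamma p_e(\gamma|A)$ is continuous in $A$. This sum is $1$ for finite $A$, and hence for all $A$.

(ii): Let $w_1,w_2,\dots$ be i.i.d.\ words with law proportional to $M^{-|w|}$, and let $z_1,z_2,\dots$ be independent uniform variables. Output $\gamma(w_i)$ for the first $i$ such that $z_i<\alpha(w_i,A)$. By \eqref{E:words}, the output has law $p_e(\cdot|A)$.

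Let $N$ be the first $i$ with $w_i=0$ and $z_i<1/4$, and let $K'=\bigcup_{i\le N}K(w_i)$. Whatever $A$ is, the procedure stops by time $N$, inspects only $A\cap K'$, and outputs a branch in $K'$. The variable $|K'|$ has an exponential tail. Also $K'$ is a connected set containing $e$ in a graph of bounded degree, so it has at most exponentially many possible values of each size. Hence $H(K')<\infty$. It follows that $H(K'\cup K_0)\to0$ as the finite set $K_0$ increases to $G$. Take $K=K'\cup K_0$ with $K_0$ large, and use $U$ to sample $(w_i,z_i)_i$ from its conditional law given $K$.
\end{proof}

We can now define $\mu_A$ for infinite $A$. Given finitely many vertices of $A$, sample their branches in succession using \eqref{E:branch}, deleting each branch from $A$ and skipping vertices already deleted. The outcome has a law on a countable set, and its point masses are continuous in $A$. For finite $A$ it is a marginal of $\mu_A$. Therefore $A\mapsto\mu_A$ extends to a weak$^*$ continuous equivariant map on all subsets of $G$, and the same sampling rule describes every $\mu_A$. In particular, almost surely all branches are finite and all cycles are negative.

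For $D\subseteq A$, let $\cl(D)$ be the set of vertices on the branches of the elements of $D$. We have the Markov property
\begin{equation}\label{E:markov}
\text{given $\rho|_{\cl(D)}$, the remaining arrows have law $\mu_{A\setminus\cl(D)}$.}
\end{equation}
For finite $D$ this is the sampling rule. The general case follows by martingale convergence and continuity of $A\mapsto\mu_A$.

The \emph{basin} of $v$ is the set of vertices whose branch contains $v$. Suppose that $A$ is an invariant random set and that $\rho$ has conditional law $\mu_A$. By mass transport, the mean size of a basin equals the mean length of a branch, which is finite. Every connected component of $\rho$ is a basin, so all components are finite.

\begin{prop}\label{P:stable}
Let $G$ be nonamenable, let $\Omega$ be an ergodic system, and let $D\subseteq A\subseteq G$ be equivariant functions of $\Omega$. Sample $\rho$ from $\mu_A$, and let $\Omega'$ be generated by $\Omega$ and $\rho|_{\cl(D)}$. There is an $h\in[0,\infty)$, depending only on the law of $(A,D)$, such that
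\[\Omega'\times B_\delta\cong\Omega\times B_{\delta+h}\qquad\text{for all }\delta>0.\]
If $\PP(e\in D)>0$, then $h>0$.
\end{prop}

\begin{proof}
Adjoin an independent copy $L$ of $B_{\delta/2}$. By (F2), it has a factor $(\ell_g)_{g\in G}$ consisting of i.i.d.\ uniform labels. Put
\[A_g=A\setminus\cl(\{u\in D:\ell_u<\ell_g\}).\]
Let $\Gamma_g$ be the branch of $g$ in $A_g$ if $g\in D\cap A_g$, and let $\Gamma_g$ be empty otherwise. Since basins are finite, each $v\in\cl(D)$ lies on $\Gamma_u$, where $u$ is the element of $D$ with least label in the basin of $v$. So the $\Gamma_g$ determine $\rho|_{\cl(D)}$, and $A\setminus A_g$ is the union of the $\Gamma_u$ with $\ell_u<\ell_g$.

Take $K,U,\Phi$ from Lemma \ref{L:sample} with $H(K)<\delta/2$, and let $\Phi_g$ be the translate of $\Phi$ by $g$. Given $\Omega'\times L$, choose pairs $(K_g,U_g)$ independently as follows. If $g\in D\cap A_g$, use the law of $(gK,U)$ conditioned on the event
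\begin{equation}\label{E:recursion}
\Gamma_g=\Phi_g(K_g,U_g,A_g\cap K_g).
\end{equation}
Otherwise use the law of $(gK,U)$ itself. Let $\Sigma$ be the system generated by $\Omega'$, $L$ and $(K_g)_g$. We will compute $\Sigma$ in two ways.

\emph{Claim 1: given $\Omega\times L$, the pairs $(K_g,U_g)$ are independent, with the laws of $(gK,U)$.}

Fix the point of $\Omega\times L$, and condition on $(\Gamma_u,K_u,U_u)$ for all $u$ with $\ell_u<\ell_g$. The pairs in this list were sampled using only the branches in the list. So by \eqref{E:markov}, if $g\in D\cap A_g$ then $\Gamma_g$ has conditional law $p_g(\cdot|A_g)$. Averaging over $\Gamma_g$ undoes the conditioning in \eqref{E:recursion}, so $(K_g,U_g)$ has the law of $(gK,U)$. The claim follows on listing any finite subset of $G$ in the order of its labels.

Write $u\to g$ if $\ell_u<\ell_g$ and $K_u\cap K_g\ne\emptyset$. The \emph{rank} of $g$ is the supremum of the lengths $m$ of chains $g_m\to\dots\to g_0=g$.

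\emph{Claim 2: almost surely all ranks are finite.}

For finite sets $C,C'$, at most $|C||C'|$ translates of $C'$ meet $C$. The vertices of a chain are distinct, and $m+1$ given labels are in a prescribed order with probability $1/(m+1)!$. By Claim 1, the expected number of chains of length $m$ ending at $e$ is at most $(\E|K|^2)^{m+1}/(m+1)!$. This tends to zero, which proves the claim.

Since $\Gamma_u\subseteq K_u$, the set $A_g\cap K_g$ is obtained from $A\cap K_g$ by deleting the $\Gamma_u$ with $u\to g$. Condition on $\Omega$, $L$ and all the $K_g$; this determines the ranks. By \eqref{E:recursion} and induction, the branches at vertices of rank less than $m$ are functions of the $U_u$ at those vertices. Given these branches, the branches at the vertices of rank $m$ are therefore independent. By Claim 2, $\Sigma$ is obtained from the free ergodic system $\Omega\times L\times B_{H(K)}$ by a sequence of independent extensions, one for each rank. Their entropies add up to
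\[b=H(\Gamma_e\mid\Omega,A_e,K_e)\le(\E|K|+1)\log M<\infty.\]
By Lemma \ref{L:indep}, $\Sigma\cong\Omega\times B_{\delta/2+H(K)+b}$. In particular, its factor $\Omega'\times L$ is ergodic.

By construction, $\Sigma$ is also an independent extension of the free system $\Omega'\times L$, with entropy
\[a=H(K_e\mid\Omega,A_e,\Gamma_e)<\delta/2.\]
Hence $\Sigma\cong\Omega'\times B_{\delta/2+a}$. Since $K_e$ is independent of $(\Omega,A_e)$, the chain rule gives $H(K)+b=a+h$, where
\[h=H(\Gamma_e\mid\Omega,A_e)=\E\big[1_{\{e\in D\cap A_e\}}H(p_e(\cdot|A_e))\big].\]
Taking the product of both descriptions of $\Sigma$ with $B_{\delta/2-a}$ gives the required isomorphism.

If $\PP(e\in D)>0$, then some $\Gamma_g$ is nonempty with positive probability, so $\PP(e\in D\cap A_e)>0$. By \eqref{E:branch}, both $0$ and $1$ have positive probability of being the first arrow of a branch. So $h>0$.
\end{proof}

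\section{Coding by forests}

We keep the notation of Section \ref{S:forests}. For $t\in\R$, let
\[\tau_j(t)=\int_0^t1_{[j,j+1)+M\Z}(r)\,dr,\]
so that $\sum_j\tau_j(t)=t$. For bounded $t\in\R^A$, define
\[F_A(t)_v=t_v-\sum_{(u,j)\to v}\sigma_j\tau_j(t_u)\quad(v\in A),\qquad\Psi_A(t)=\big(F_A(t)-\tfrac12\big)\Delta_A^{-1}\bmod1.\]
The sum is over the non-null arrows $j$ at vertices $u\in A$ with head $v$, and $\frac12$ denotes a constant vector. We omit the subscript when $A=G$. For bounded $k\in\Z^A$, a configuration $\rho$, and $z\in[0,1]^A$, we have
\begin{equation}\label{E:F}
F_A(t+Mk)=F_A(t)+k\Delta_A,\qquad F_A(\rho+z)=F_A(\rho)+z(1-P_\rho),\qquad F_A(\rho)\in\Z^A.
\end{equation}

A \emph{marked forest} on $A$ is a pair $(\rho,\phi)$, where $\rho$ is a configuration with finite components and only negative cycles, and $\phi\in\T^A$ solves $\phi(1-P_\rho)=\frac12$. That is,
\begin{equation}\label{E:mark}
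\phi_v=\tfrac12+\sum_{u\text{ a child of }v}\sigma_{\rho_u}\phi_u.
\end{equation}
Given $\rho$, the solution is unique off the cycles, and there are two choices on each cycle.

Given also $\eta\in(0,1)^A$, put $\theta=\eta(1-P_\rho)^{-1}$, computed on each component. Row $u$ of $(1-P_\rho)^{-1}$ is supported on the branch of $u$, where its entries are $\pm1$ or $\pm\frac12$. So $|\theta_v|$ is at most the size of the basin of $v$. Each $\theta_v$ is a nonzero rational linear form in $\eta$, so for almost every $\eta$, no $\theta_v$ vanishes for any marked forest. Define $t_v$ by
\[t_v\equiv\phi_v\bmod1,\qquad t_v\in\begin{cases}[\rho_v,\rho_v+1)&\text{if }\theta_v>0,\\(\rho_v,\rho_v+1]&\text{if }\theta_v<0.\end{cases}\]
Then $\rho_v<t_v+\varepsilon\theta_v<\rho_v+1$ for all small $\varepsilon>0$. By \eqref{E:F}, the coordinatewise one-sided derivative of $F_A$ at $t$ in the direction $\theta$ is $\eta$. Also by \eqref{E:F}, the point $x=\Psi_A(t)$ satisfies $x\Delta_A=0$. We call $x$ the \emph{code} of $(\eta,\rho,\phi)$.

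The next lemma will be used to decide what can be recovered from the code.

\begin{lem}\label{L:compare}
Let $t,t',\theta,\theta'$ be jointly invariant real processes on $G$, with $t,t'$ uniformly bounded and $\theta_e,\theta'_e$ integrable. Suppose that $F(t)=F(t')$, and that the one-sided derivative of $F$ at $t$ in the direction $\theta$ equals that at $t'$ in the direction $\theta'$. Put
\[d_u=(t'_u+\varepsilon\theta'_u)-(t_u+\varepsilon\theta_u),\qquad a_{u,j}=\tau_j(t'_u+\varepsilon\theta'_u)-\tau_j(t_u+\varepsilon\theta_u).\]
Then almost surely, for each $u$ and $j$, the following holds for all sufficiently small $\varepsilon>0$: if $a_{u,j}\ne0$, then $j$ is non-null, and $d_{us_j}$ is nonzero and has the sign of $\sigma_jd_u$.

The same holds for deterministic vectors on a finite set $A$, with $F_A$ in place of $F$, if arrows leaving $A$ are counted as null.
\end{lem}

\begin{proof}
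Each nonzero $a_{u,j}$ has the sign of $d_u$, and $\sum_j|a_{u,j}|=|d_u|$. Let $r=F(t'+\varepsilon\theta')-F(t+\varepsilon\theta)$, so that
\begin{equation}\label{E:flow}
d_v=r_v+\sum_{(u,j)\to v}\sigma_ja_{u,j}.
\end{equation}
By hypothesis $r_e/\varepsilon\to0$. As the $\tau_j$ are Lipschitz, dominated convergence gives $\E|r_e|=o(\varepsilon)$. Consider
\[\lambda_v=\Big(|r_v|+\sum_{(u,j)\to v}|a_{u,j}|-|d_v|\Big)+\sum_{j\text{ null}}|a_{v,j}|.\]
Both summands are nonnegative. By invariance, $\E\sum_{(u,j)\to e}|a_{u,j}|=\sum_{j\text{ non-null}}\E|a_{e,j}|$, so $\E\lambda_e=\E|r_e|=o(\varepsilon)$. Now $\lambda_v$ is an affine function of $\varepsilon$ for small $\varepsilon>0$, and Fatou's lemma shows that this affine function is almost surely zero. Thus, for small $\varepsilon$, we have $a_{v,j}=0$ for null $j$, and there is no cancellation in \eqref{E:flow}. This is the assertion. On a finite set, sum over $v$ instead of taking expectations.
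\end{proof}

Suppose we know only that $\Psi(t)=\Psi(t')$. Then $k=(F(t')-F(t))\Delta^{-1}$ is a bounded, integer-valued, equivariant function of $(t,t')$. By \eqref{E:F}, replacing $t'$ by $t'-Mk$ achieves $F(t)=F(t')$ without changing the derivatives. We will make this replacement without comment, also for finite $A$.

\begin{prop}\label{P:code}
Let $\eta$ be i.i.d.\ uniform on $(0,1)$.
\begin{enumerate}[(i)]
\item Let $(\rho,\phi)$ be any random marked forest on $G$ which is jointly invariant with $\eta$ and has $\E|\theta_e|<\infty$. Then $(\rho,\phi)$ is almost surely a function of $\eta$ and the code $x$.
\item Let $\rho$ have law $\mu_G$, let $\phi$ be chosen uniformly and independently on its cycles, and let $(\rho,\phi)$ be independent of $\eta$. Then $x$ is Haar distributed on $X_f$ and is independent of $\eta$.
\end{enumerate}
\end{prop}

\begin{proof}
(i): Take two copies $(\rho,\phi)$ and $(\rho',\phi')$ which are conditionally independent given $(\eta,x)$. It suffices to show that they agree. Both derivatives equal $\eta$, so Lemma \ref{L:compare} applies. Fix $u$, and take $\varepsilon$ small enough for all the vertices $v$ on the $\rho$-branch of $u$. Since $t_v+\varepsilon\theta_v\in(\rho_v,\rho_v+1)$, the condition $d_v\ne0$ implies $a_{v,\rho_v}\ne0$. So if $d_u\ne0$, then by induction along the branch, all its arrows are non-null and each multiplies the sign of $d$ by its own sign. This is impossible, because the branch ends in a null arrow or a negative cycle. Hence $d_u=0$ for all small $\varepsilon$, which gives $\rho_u=\rho'_u$ and $\phi_u=\phi'_u$.

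(ii): Let $A$ be finite and put $X_A=\{x\in\T^A:x\Delta_A=0\}$. For almost every $\eta$, the argument of (i) shows that coding is an injection from the marked forests on $A$ into $X_A$. By \eqref{E:det}, both sets have $\det\Delta_A$ elements. Sampling $\rho$ from $\mu_A$ and then $\phi$ uniformly gives a uniform marked forest. Its code is therefore uniform on $X_A$ and independent of $\eta$.

Let $A$ increase to $G$ along a sequence of finite sets. The value $t_v$ is determined by $\eta$ and the marked component of $v$. Prescribing a finite component is a cylinder event, and components are finite under $\mu_G$. So the finite-dimensional laws of $(\eta,t)$ converge. By uniform convergence of the Neumann series, so do those of $(\eta,x)$. Thus $x$ is independent of $\eta$, and its law, which is supported on $X_f$, is the limit of the uniform measures on $X_A$.

View a character of $\T^G$ as a finitely supported integer column vector $\alpha$. For large $A$, it is trivial on $X_A$ if and only if $\Delta_A^{-1}\alpha$ is integral. If this happens for infinitely many $A$, then $\beta=\Delta^{-1}\alpha$ is integral and summable, hence finitely supported, and $\alpha=\Delta\beta$ is trivial on $X_f$. So every nontrivial character of $X_f$ has mean zero under the law of $x$.
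\end{proof}

\section{Isomorphism}

For nonamenable $G$, the last two sections show that $X_f\times B_\delta$ is Bernoulli for every $\delta>0$. To remove $B_\delta$, we find fair coins inside $X_f$ which can be read without knowing $\eta$, and use them as the source of the auxiliary randomness. Let $\Lambda$ be the subgroup generated by $S=\{s_j:\sigma_j\ne0\}$.

\begin{prop}\label{P:nonamenable}
If $\Lambda$ is nonamenable, then $X_f\cong B_h$ for some $h<\infty$.
\end{prop}

\begin{proof}
There is an $s\in S$ such that $S\setminus\{s^{-1}\}$ has at least two elements. Indeed, any $s\in S$ with $s^2\ne e$ will do, as $\Lambda$ is not cyclic. If $S$ consists of involutions, then $|S|\ge3$ because dihedral groups are amenable, and again any $s$ will do. Number the arrows so that $1$ and $2$ are non-null and $s_1,s_2\ne s^{-1}$. Fix a non-null arrow $j_*$ with $s_{j_*}=s$.

Let $L=B_\delta$, with $\delta>0$ to be chosen later, and use (F2) to realize $\eta$ as a factor of $L$. Take $(\rho,\phi)$ as in Proposition \ref{P:code}(ii), independent of $L$. Then the code $x$ is Haar distributed and independent of $L$. Put
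\[O=\{v:t_v=\tfrac12\},\qquad I=\{v:t_v\in\{1,2\},\ vs_1\in O,\ vs_2\in O\}.\]
We call the values $t_v$, for $v\in I$, the \emph{bits}. Note that $\rho=0$ on $O$ and $\phi=0$ on $I$.

\emph{Claim 1: $I$ and the bits are functions of $x$.}

Take copies $t,t'$ which are conditionally independent given $x$, and apply Lemma \ref{L:compare} with both directions equal to zero. If $u\in O$ and $d_u\ne0$, then $a_{u,0}\ne0$, which is impossible. So $d=0$ on $O$. If $v\in I$ and $d_v\ne0$, then $a_{v,j}\ne0$ for some $j\in\{0,1,2\}$. This is also impossible, since each of these arrows is null or has its head in $O$. Thus $t=t'$ on $O\cup I$, and the claim follows by symmetry.

To \emph{flip} $v\in I$ is to exchange the values $1$ and $2$ of $\rho_v$ if $\theta_v>0$, and the values $0$ and $1$ of $\rho_v$ if $\theta_v<0$. Suppose that we flip any subset of $I$. Both before and after the flips, a branch through a flipped vertex either stops there or moves to $O$ and stops. So the cycles are unchanged, the basins and the values of $\theta$ are unchanged off $O$, and the components remain finite. The solutions of \eqref{E:mark} are unchanged, because they vanish on $I$. It follows that $t$ changes only by exchanging $1$ and $2$ at the flipped vertices. In particular, flips preserve $O$, $I$ and
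\[I^+=\{v\in I:\theta_v>0\}.\]
Let $\rho^\flat$ be the result of flipping every bit equal to $2$, and let $x^\flat$ be the code of $(\eta,\rho^\flat,\phi)$. Writing $\mathbf 1_v$ for the indicator of $\{v\}$, we have
\[x=x^\flat+\Big(\sum_{v\in I,\,t_v=2}(\mathbf 1_v-\sigma_1\mathbf 1_{vs_1})\Big)\Delta^{-1}\bmod1.\]
By Claim 1, $X^\flat=(I,x^\flat)$ is a factor of $X_f$, and together with the bits it generates $X_f$. Let $Y^\flat=(L,\rho^\flat,\phi)$.

\emph{Claim 2: $Y^\flat\cong L\times X^\flat$, and given $Y^\flat$ the bits are independent fair coins.}

Clearly $Y^\flat$ determines $L$ and $X^\flat$, which are independent. The converse follows from Proposition \ref{P:code}(i) applied to $(\rho^\flat,\phi)$. Its integrability hypothesis holds because $\theta$ changes only on $O$, and the children of a vertex lie outside $O$.

Next, condition on all the arrows except $\rho_v$, on the event $\rho_{vs_1}=\rho_{vs_2}=0$. The values $\rho_v=0,1,2$ are equally likely: this holds for finite $A$ by \eqref{E:det}, and passes to the limit. So flipping $v$ whenever $v\in I$ is a measure-preserving involution which fixes $Y^\flat$. The conditional law of the bits is thus invariant under each single flip, and so it is the uniform product measure. This proves Claim 2.

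Let $D=\{v:\eta_v<1/2\}$. Fix a finite set $W$ containing $W_0\cup W_0S^{-1}$, where $W_0=\{e,s^{-1},s_1,s_2\}$. Let $J$ be the set of $v$ such that
\[vW\subseteq D,\qquad\eta_v>\eta_{vs^{-1}},\qquad\rho_v\in\{1,2\},\qquad\rho_{vs^{-1}}=j_*,\qquad\rho=0\text{ on }vW\setminus\{v,vs^{-1}\}.\]
This pattern has no cycle, since $s_1,s_2\ne s^{-1}$, and all its heads lie in $vW$. So $\PP(e\in J)>0$ by \eqref{E:branch}.

\emph{Claim 3: $J\subseteq I^+$, flips in $I^+$ preserve $J$, and $X^\flat$ is free.}

Let $v\in J$. Then $vs^{-1}$ has no children and is the only child of $v$. Hence $\phi_{vs^{-1}}=\frac12$, $\phi_v=0$ and $\theta_v=\eta_v\pm\eta_{vs^{-1}}>0$. The vertices $vs_1$ and $vs_2$ carry the arrow $0$ and have no child except possibly $v$, so they lie in $O$. Thus $v\in I^+$. No other vertex of $vW$ lies in $I^+$, so $v$ remains in $J$ after any flips in $I^+$. Since flips are involutions, they preserve $J$.

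Let $g\ne e$. With positive probability, $e\in J$ and also $\rho=0$ on $gS^{-1}\setminus\{e,s^{-1}\}$. Then $g$ has no child except possibly $e$, so $\phi_g=\frac12$. On this event $e\in I$ and $g\notin I$. So $X^\flat$ is faithful. It is mixing by Theorem \ref{T:split}, and hence free by (F3). This proves Claim 3.

Let $\rho^J$ be obtained from $\rho$ by setting $\rho_v=1$ for all $v\in J$. Let $R=\cl(D)$. This set is the same for $\rho$ and $\rho^J$, because $v,vs_1,vs_2\in D$ for $v\in J$. Consider the systems
\[Z=(L,\rho^J),\qquad\Omega_0=(L,\rho^J|_R),\qquad\Omega_1=(L,\rho|_R).\]
Each of them determines $J$. They are free because they contain $L$. They are ergodic because they are factors of $(L,\rho,\phi)\cong L\times X_f$. Put
\[\iota=\PP(e\in I)\log2,\qquad\beta=\PP(e\in J)\log2,\qquad\text{so that }0<\beta\le\iota.\]

We collect five isomorphisms. By Claims 2 and 3 and Lemma \ref{L:indep},
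\begin{equation}\label{E:one}
X_f\cong X^\flat\times B_\iota.
\end{equation}
Starting from $Y^\flat$, adjoin the bits on $I\setminus I^+$. By Claim 3 this determines $J$, and we then adjoin the bits on $I^+\setminus J$. These two independent extensions produce $(L,\rho^J,\phi)$. That system is also an independent extension of $Z$, of some entropy $c\in[0,\log2]$: on each cycle, record $\phi$ at the vertex where $\eta$ is least. Hence
\begin{equation}\label{E:two}
X^\flat\times B_{\delta+\iota-\beta}\cong Z\times B_c.
\end{equation}
By \eqref{E:markov}, the arrows off $R$ have law $\mu_{G\setminus R}$ given $\Omega_1$, and hence also given $\Omega_0$. With positive probability $e\notin D$ and $e$ has no children, and then $e\notin R$. So Proposition \ref{P:stable}, with both of its sets equal to $G\setminus R$, gives an $h_2>0$ such that
\begin{equation}\label{E:three}
Z\times B_a\cong\Omega_0\times B_{a+h_2}\qquad\text{for all }a>0.
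\end{equation}
The bits on $J$ are independent fair coins given $(L,\rho^J,\phi)$, and hence given $\Omega_0$. So
\begin{equation}\label{E:four}
\Omega_0\times B_\beta\cong\Omega_1.
\end{equation}
Finally, Proposition \ref{P:stable} for the sets $D\subseteq G$ gives an $h_1$ such that
\begin{equation}\label{E:five}
\Omega_1\times B_a\cong L\times B_{a+h_1}\qquad\text{for all }a>0.
\end{equation}

The numbers $\beta$ and $h_2$ depend only on the law of $(\eta,\rho)$, and not on $\delta$. We may therefore choose $\delta<\min(\beta,h_2)$. Applying \eqref{E:one}--\eqref{E:five} in order, we obtain
\[X_f\cong X^\flat\times B_\iota\cong Z\times B_{c+\beta-\delta}\cong\Omega_0\times B_{c+\beta+h_2-\delta}\cong\Omega_1\times B_{c+h_2-\delta}\cong B_{c+h_1+h_2}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:iso}]
Normalize $f$ as in \eqref{E:arrows}. If $S$ is empty, then $X_f\cong(\Z/M\Z)^G$, so assume that $S\ne\emptyset$.

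We first determine when the action is faithful. Suppose that $g\ne e$ acts trivially. Then $g-1=\alpha f$ for some $\alpha\in\Z(G)$, and $\|\alpha\|_1\le\|\alpha f\|_1=2$ by lopsidedness. If $\alpha$ were supported at one point, then $\alpha f$ would have a coefficient of modulus at least $M\geq 2$. So $\alpha=\pm u\pm v$ with $u\ne v$. The coefficients of $\alpha f$ at $u$ and $v$ have modulus at most $1$, which forces $|f(v^{-1}u)|=|f(u^{-1}v)|=M-1$. Thus $s=u^{-1}v$ is an involution and $f=M\pm(M-1)s$. Comparing supports gives $\{u,v\}=\{e,g\}$, so $g=s$. Summing coefficients gives $\alpha=\pm(1-s)$, and then $f=M+(M-1)s$. The kernel of the action is $\{e,s\}$, so $s$ is central.

Conversely, for $f=M+(M-1)s$ with $s$ a central involution, we have $(1-s)f=1-s$. So $s$ acts trivially, and $X_f\cong(\Z/(2M-1)\Z)^{G/\langle s\rangle}$. Therefore the action is faithful precisely when \eqref{E:exception} fails, and we assume this from now on.

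If $\Lambda$ is nonamenable, we use Proposition \ref{P:nonamenable}. In general, the restrictions of $x\in X_f$ to the left cosets of $\Lambda$ are independent, and $X_f$ is coinduced from the action of $\Lambda$ defined by $f$. If $\Lambda$ is infinite and amenable, the latter action is faithful by the argument above, so it is Bernoulli of finite entropy by Theorem \ref{T:split}(i). The coinduced action is Bernoulli with the same base.

It remains to treat finite $\Lambda$. On each coset, $x$ has $\det\Delta_\Lambda$ equally likely values. Counting the configurations with at most one non-null arrow in \eqref{E:det} shows that $\det\Delta_\Lambda\ge3$. Fix $b\notin\Lambda$, and make $G/\Lambda$ a locally finite graph by joining $g\Lambda$ to $gb\Lambda$ for all $g\in G$. Call a coset \emph{isolated} if $x$ is nonzero on it and zero on all its neighbors. Let $X'$ be the factor which records the set of isolated cosets and the values of $x$ on all other cosets.

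An element acting trivially on $X'$ fixes every coset, since $X'$ determines the i.i.d.\ set of cosets on which $x=0$. It also fixes every value of $x$ on every coset, since each value occurs with positive probability while that coset is not isolated. So $X'$ is faithful, and it is free by Theorem \ref{T:split} and (F3).

Over a free system we can equivariantly select a point in each coset, so Lemma \ref{L:indep} applies to independent labels on cosets. Given $X'$, the values on the isolated cosets are independent and uniform among the nonzero values. Hence $X_f\cong X'\times B_a$ for some $a\in(0,\infty)$. In turn, $X'\times B_a$ is obtained from $B_a$ by two independent extensions: first adjoin the set of cosets on which $x=0$, and then the values on the nonisolated cosets. So it is Bernoulli with finite base entropy.
\end{proof}

\begin{cor}\label{C:expansive}
If $f\in\Z(G)$ is invertible in $\ell^1(G)$, then there is an $a\in\Z(G)$ such that $X_f\times X_a$ is a Bernoulli shift with finite base entropy.
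\end{cor}

\begin{proof}
The section in the proof of Theorem \ref{T:split} is now defined everywhere. For any $a\in\Z(G)$ we have $X_{af}=\pi^{-1}(X_a)$, so the same proof gives $X_{af}\cong X_f\times X_a$. Choose a finitely supported rational $a_0$ with $\|a_0f-1\|_1<1$, and let $a$ be a positive multiple of $a_0$ with even integer coefficients. Then $af$ is lopsided and is not of the form \eqref{E:exception}, so Theorem \ref{T:iso} applies.
\end{proof}

\section{An algebraic action which is not a factor of a Bernoulli shift}

\begin{proof}[Proof of Theorem \ref{T:example}]
Let $\K_0\subset\K_1\subset\cdots$ be the finite fields of orders $q_k=2^{2^k}$, with trace maps $\operatorname{Tr}_k\colon\K_k\to\K_{k-1}$. Let $G=\bigoplus_{k\ge1}\K_k^\times$, and let $G_k$ be the product of the first $k$ summands. Consider the sequences of functions $y_k\colon G\to\K_k$, $k\ge0$, such that for every $k\ge1$:
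\begin{enumerate}[(a)]
\item $y_k(g)$ does not depend on $g_1,\dots,g_k$;
\item $y_{k-1}(g)-\operatorname{Tr}_k(g_ky_k(g))$ does not depend on $g_k$.
\end{enumerate}
These sequences form a compact group. Let $X\le\K_0^G$ be its image under $(y_k)_k\mapsto y_0$. For $u\in G$, the functions $g\mapsto u_1\cdots u_k\,y_k(ug)$ again satisfy (a) and (b), so $X$ is invariant.

If $y_k(g)\ne0$, then by (b), $y_{k-1}$ vanishes for at most $q_{k-1}$ of the $q_k-1$ values of $g_k$, the later coordinates being fixed. By induction,
\begin{equation}\label{E:distance}
y_k(g)\ne0\quad\Longrightarrow\quad\frac{|\{v\in gG_k:y_0(v)\ne0\}|}{|G_k|}\ge c:=\prod_{j\ge1}\Big(1-\frac{q_{j-1}}{q_j-1}\Big)>0.
\end{equation}
In particular $y_0$ determines the whole sequence, and $\chi_k(y_0)=y_k(e)$ defines a continuous homomorphism $\chi_k\colon X\to\K_k$.

Suppose that $y_0,\dots,y_k$ are given on $G_k$ and satisfy (a) and (b) there. Extend them to $G_{k+1}$ so as not to depend on $g_{k+1}$, extend by zero off $G_{k+1}$, and put $y_j=0$ for $j>k$. The result satisfies (a) and (b). So the finitely supported points are dense in $X$. Taking $y_k$ to be any constant and $y_{j-1}(g)=\operatorname{Tr}_j(g_jy_j(g))$ for $j\le k$ shows that $\chi_k$ is onto. The case $k=0$ shows that $1_{G_1}\in X$.

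An element acting trivially on $X$ must therefore lie in $G_1$. Since $u\in G_1$ multiplies $\chi_1$ by $u_1^{-1}$, the action is faithful. It is mixing because its homoclinic points are dense, so it is free by (F3). By \cite[Theorem 1.3]{H2}, a faithful algebraic action of an infinite amenable group with dense square summable homoclinic points has completely positive entropy and is weakly equivalent to a Bernoulli shift. This applies to $X$.

Suppose that $X$ is a factor of a Bernoulli shift. Then a Haar random point can be written as $x=\Theta(\zeta)$, where $\Theta$ is equivariant and $\zeta$ is an i.i.d.\ standard Gaussian process on $G$. For $0<r<1$, let $\zeta'=r\zeta+\sqrt{1-r^2}\,\zeta''$, with $\zeta''$ an independent copy of $\zeta$, and put $x'=\Theta(\zeta')$. Gaussian hypercontractivity \cite{Nel} gives $\PP(\zeta\in E,\ \zeta'\in E)\le\PP(\zeta\in E)^{2/(1+r)}$ for every measurable set $E$. Since $\chi_k(x)$ is uniform on $\K_k$,
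\[\PP(\chi_k(x)=\chi_k(x'))\le q_k^{1-2/(1+r)}\to0\qquad\text{as }k\to\infty.\]
Apply \eqref{E:distance} to $x-x'$ and take expectations. By invariance we obtain $\PP(x_e\ne x'_e)\ge c$, for every $r<1$. On the other hand, $\PP(x_e\ne x'_e)\to0$ as $r\to1$, as we see by approximating $x_e$ in $L^2$ by bounded continuous functions of finitely many coordinates of $\zeta$. This is a contradiction.
\end{proof}

\end{document}
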